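\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}

\renewcommand{\a}{\alpha}
\newcommand{\s}{\sigma}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}
\newcommand{\cl}{{\rm cl}}
\newcommand{\vs}{\vspace{3mm}}

\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remk}{Remark}

\begin{document}

\title{On the schemes conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An $m$-scheme is a combinatorial model for the orbits of a permutation group on tuples of length at most $m$, and a matching is the feature of this model that a base produces. The schemes conjecture of Ivanyos, Karpinski and Saxena predicts that, for some absolute constant $m$, every homogeneous antisymmetric $m$-scheme has a matching. For schemes that come from groups, this follows from Seress's bound on the base size of a primitive group of odd order. For arbitrary schemes on $n$ points, the known bounds on $m$ have order $\log n$. We prove that $m=O(\sqrt{\log n})$ suffices. Assuming the generalized Riemann hypothesis, it follows that polynomials of degree $n$ over $\mathbb{F}_q$ can be factored deterministically in time $n^{O(\sqrt{\log n})}(\log q)^{O(1)}$, which improves Evdokimov's bound from 1994.
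\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Consider a group $G$ of permutations of a finite set $\Omega$, with $|\Omega|=n$. A tuple of points fixed by no element of $G$ other than the identity is called a \emph{base}, and $b(G)$ is the length of a shortest one. For primitive groups, this invariant is now well understood. Pyber conjectured that $b(G)$ lies within a constant factor of $\log|G|/\log n$. Burness and Seress \cite{BS} proved this for the non-affine groups, and Duyan, Halasi and Mar\'oti \cite{DHM} completed the proof (see \cite{HLM} for explicit constants). One of the first cases to be settled was the solvable one, where Seress \cite{Seress} showed that $b(G)\leqs 4$, and that $b(G)\leqs 3$ if $|G|$ is odd.

All of these theorems are proved by analysing the group. In some applications, however, there is no group to analyse. One has only a partition of the tuples of length at most $m$ into \emph{colors}, which satisfy the same counting identities as orbits do. Ivanyos, Karpinski and Saxena \cite{IKS} call such a system an \emph{$m$-scheme}. It is \emph{homogeneous} if all points have the same color, and \emph{antisymmetric} if reordering a tuple of distinct points always changes its color. A \emph{matching} is a color that is the graph of a bijection from a shorter color to itself (precise definitions are in Section \ref{ss:def}).

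Matchings take the place of bases in this setting. Indeed, if $(x_1,\ldots,x_b)$ is a shortest base for $G\neq 1$, then the stabilizer of $x_1,\ldots,x_{b-1}$ acts regularly on the orbit containing $x_b$. For any other point $y$ of this orbit, the $G$-orbit of $(x_1,\ldots,x_b,y)$ is a matching. Moreover, if the orbits of $G$ on pairs are antisymmetric then $|G|$ is odd. The group-free counterpart of Seress's theorem is therefore the \emph{schemes conjecture} \cite{IKS,AIKS}: there is an absolute constant $m$ such that every homogeneous antisymmetric $m$-scheme on at least two points has a matching. Under the generalized Riemann hypothesis (GRH), this would give a deterministic polynomial time algorithm for factoring polynomials over finite fields.

The conjecture has been studied in the following settings:
\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[(i)] Arbitrary schemes: a halving argument of Evdokimov \cite{Evd} shows that $m>\log n$ suffices (see \cite{IKS}). Later work reduced the constant in front of $\log n$ (see \cite{AIKS,GuoT}).
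\item[(ii)] Schemes formed by the orbits of a group: Ivanyos, Karpinski and Saxena \cite{IKS} deduced from \cite{Seress} that $m=4$ suffices.
\item[(iii)] Schemes on a prime number $n$ of points, where $n-1$ has a large smooth divisor: see \cite{IKS,AIKS}.
\end{itemize}

In related work, Guo \cite{GuoT,GuoP} used bounds on base sizes to factor polynomials whose Galois groups are suitably restricted, and in \cite{GuoL} he improved on Evdokimov's bound for linear Galois groups. To the best of our knowledge, no bound of the form $m=o(\log n)$ has been proved for arbitrary schemes. Our main result gives such a bound, with a power saving.

\begin{theorem}\label{tt:main}
There is an absolute constant $c$ such that every homogeneous antisymmetric $m$-scheme on $n\geqs 2$ points with
$$m>c\sqrt{\log n}$$
has a matching.
\end{theorem}

Evdokimov \cite{Evd} proved that, under GRH, a polynomial of degree $n$ over $\mathbb{F}_q$ can be factored deterministically in time $n^{O(\log n)}(\log q)^{O(1)}$. Theorem \ref{tt:main} reduces the exponent.

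\begin{theorem}\label{tt:fac}
Assume GRH. There is a deterministic algorithm that factors a polynomial of degree $n\geqs 2$ over $\mathbb{F}_q$ into irreducibles in time
$$n^{O(\sqrt{\log n})}(\log q)^{O(1)}.$$
\end{theorem}

\begin{remk}\label{r:1}
Theorem \ref{tt:main} falls short of the schemes conjecture, which asks for a constant value of $m$. Its proof is elementary, and uses neither GRH nor any group theory. We follow the definition of a matching in \cite{AIKS}, which allows several coordinates to be deleted at once and is wider than the one in \cite{IKS}. We have not tried to optimize $c$.
\end{remk}

Fixing a tuple of points divides $\Omega$ into \emph{classes}, which behave like the orbits of a pointwise stabilizer. Evdokimov's argument halves the smallest nontrivial class each time a point is fixed. We will deduce Theorem \ref{tt:main} from the next result, which gains a factor of $2^{c'\sqrt{\log n}}$ per point, for an absolute constant $c'>0$.

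\vs

\noindent\textbf{Theorem \ref{t:key}.} \emph{Let $n$ be sufficiently large and set $t=\sqrt{\log n}$. Consider a homogeneous antisymmetric $m$-scheme on $n$ points, with $m\geqs 5000t$ and with no matching. Then either fixing one point produces a class $X$ with $2\leqs|X|\leqs 2^{-t}n$, or fixing at most $2500t$ points produces a class $X$ with $2\leqs|X|\leqs n^{19/20}$.}

\vs

The proof occupies most of Section \ref{s:small}. Assuming that all nontrivial classes are large, we show that their number grows too quickly as points are fixed. The main step (Section \ref{ss:triple}) turns many classes into many colors of triples, by proving that certain triple products are linearly independent. This works unless many of the classes are in bijection with one another, and the absence of matchings limits how often that can happen (Section \ref{ss:closed}). The first argument is in the spirit of the use of triple intersection numbers by Cameron, Goethals and Seidel \cite{CGS}. The second treats the points determined by a tuple as a pregeometry, as is customary in model theory (compare \cite{Hr}). We prove Theorem \ref{tt:main} in Section \ref{ss:main} and Theorem \ref{tt:fac} in Section \ref{s:fac}.

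\vs

\noindent\textbf{Notation.} Logarithms are taken to the base $2$. We write $\Omega^{(a)}$ for the set of $a$-tuples of distinct points of $\Omega$. Juxtaposition denotes concatenation, so $Sx$ is the tuple $S$ followed by the point $x$. The \emph{density} of a relation $R$ on a set $X\times Y$ is $|R\cap(X\times Y)|/(|X||Y|)$. Norms of real vectors are Euclidean.

\section{Preliminaries}\label{s:prel}

\subsection{Schemes and matchings}\label{ss:def}

An \emph{$m$-scheme} on $\Omega$ consists of a partition of $\Omega^{(a)}$ into \emph{colors}, for each $1\leqs a\leqs m$, such that the following hold for every color $P\subseteq\Omega^{(a)}$:
\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[(i)] Each permutation of the coordinates maps $P$ onto a color.
\item[(ii)] If $a\geqs 2$, then deleting a coordinate maps $P$ onto a color, and all fibers of this map have the same size.
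\end{itemize}
These are the invariance, compatibility and regularity axioms of \cite{IKS}. The scheme is \emph{homogeneous} if $\Omega^{(1)}$ is a single color. It is \emph{antisymmetric} if no nontrivial permutation of the coordinates maps a color onto itself.

For a nonempty set $I$ of coordinates, let $\pi_I$ be the map that retains the coordinates in $I$, in their given order. Following \cite{AIKS}, a color $P$ is a \emph{matching} if there are sets $I\neq I'$ such that
$$\pi_I(P)=\pi_{I'}(P)\quad\mbox{and}\quad|\pi_I(P)|=|P|.$$
For brevity, we call a scheme \emph{admissible} if it is homogeneous and antisymmetric, has at least two points, and has no matching.

\subsection{Types and classes}\label{ss:types}

Fix an $m$-scheme on $\Omega$. In this subsection all tuples have length at most $m$, and they may have repeated entries. The \emph{type} of a tuple records which entries are equal, together with the color of the tuple that remains when repetitions are deleted. The axioms have the following consequences:
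\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[(T1)] The type of a tuple determines the type of each of its subtuples, taken in any order.
\item[(T2)] For a given type $\tau$, the number of tuples $\bar v$ such that $\bar u\bar v$ has type $\tau$ depends only on the type of $\bar u$.
\end{itemize}

Let $S$ be a tuple. The \emph{type of $\bar u$ over $S$} is the type of $S\bar u$. A function or relation is \emph{$S$-invariant} if it depends only on the type of its arguments over $S$, and it is \emph{invariant} if this holds for the empty tuple. By (T1) and (T2), the $S$-invariant functions are closed under sums, products and summation over one of the variables.

The points of a given type over $S$ form an \emph{$S$-class}. Extending $S$ refines the classes. By (T2), an $S$-invariant relation between two $S$-classes is a biregular bipartite graph. The \emph{closure} $\cl(S)$ is the union of the $S$-classes of size $1$. It contains the entries of $S$.

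\begin{lem}\label{l:basic}
Let $S$, $\bar u$ and $\bar v$ be tuples.
\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[{\rm (i)}] If the entries of $\bar u$ lie in $\cl(S)$, then $\cl(S\bar u)=\cl(S)$.
\item[{\rm (ii)}] Suppose that the scheme has no matching, that $\bar u$ and $\bar v$ are nonempty and have the same type over $S$, and that the entries of $\bar u\bar v$ are distinct and do not occur in $S$. Then some entry of $\bar v$ lies outside $\cl(S\bar u)$.
\end{itemize}
\end{lem}

\begin{proof}
For (i), let $x$ and $x'$ lie in the same $S$-class. By (T2), there is a tuple $\bar u'$ such that $Sx'\bar u'$ and $Sx\bar u$ have the same type. By (T1), corresponding entries of $\bar u$ and $\bar u'$ lie in the same $S$-class, so $\bar u'=\bar u$. Hence $x$ and $x'$ lie in the same $S\bar u$-class.

For (ii), we may assume that $S$ has no repeated entries. Let $P$ be the color of $S\bar u\bar v$. Its projections onto the coordinates of $S\bar u$ and of $S\bar v$ are the same color. If all entries of $\bar v$ were in $\cl(S\bar u)$, then the first projection would be injective and $P$ would be a matching.
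\end{proof}

\subsection{The halving argument}\label{ss:half}

\begin{lem}\label{l:restrict}
Consider an admissible $m$-scheme. Let $S$ be a tuple of length $j<m$ and let $X$ be an $S$-class with $|X|\geqs 2$. Then the types over $S$ define an admissible $(m-j)$-scheme on $X$.
\end{lem}

\begin{proof}
No entry of $S$ lies in $X$, and we may delete any repetitions in $S$. The scheme axioms and antisymmetry are inherited, and homogeneity holds because $X$ is a class. A matching in the new scheme gives a matching in the old one, on adding the coordinates of $S$ to both $I$ and $I'$.
\end{proof}

The next lemma is Evdokimov's argument \cite{Evd}, in the language of \cite{IKS}.

\begin{lem}\label{l:half}
Consider an admissible $m$-scheme on $n$ points. If $m\geqs 2$, then $n$ is odd, and for each point $x$ every $x$-class $X\neq\{x\}$ satisfies $2\leqs|X|\leqs(n-1)/2$. In all cases, $m\leqs\log n$.
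\end{lem}

\begin{proof}
Let $m\geqs 2$. By antisymmetry, no color in $\Omega^{(2)}$ equals its transpose. By homogeneity, a color and its transpose are regular digraphs of the same valency. So $n$ is odd and $|X|\leqs(n-1)/2$. Also $|X|\geqs 2$, by Lemma \ref{l:basic}(ii). The last assertion is clear if $m=1$, and it follows in general by induction and Lemma \ref{l:restrict}.
\end{proof}

\subsection{A matrix with flat spectrum}\label{ss:flat}

\begin{lem}\label{l:flat}
Consider an admissible $m$-scheme on $n$ points, with $m\geqs 3$. There is an invariant real skew-symmetric matrix $f$, indexed by $\Omega\times\Omega$, such that every row and column has squared norm $n-1$, and $\|fv\|^2\leqs n\|v\|^2$ for all $v\in\mathbb{R}^{\Omega}$.
\end{lem}

\begin{proof}
Choose one color in $\Omega^{(2)}$ from each transposed pair. Let $B$ be the matrix with entry $1$ on the chosen colors, $-1$ on their transposes and $0$ on the diagonal. Then $B$ is invariant and skew-symmetric, and its row sums are zero. Let $J$ denote an all-one matrix. A principal submatrix of $B$ of order $n-1$ is congruent to $J-I$ modulo $2$, so its determinant is congruent to $n-2$, which is odd. Therefore the kernel of $B$ consists of the constant vectors.

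Choose a real polynomial $h$ such that $h(\theta)=\sqrt{n/\theta}$ for every nonzero eigenvalue $\theta$ of $B^TB=-B^2$, and set $f=B\,h(-B^2)$. This is an odd polynomial in $B$, so it is invariant and skew-symmetric. Moreover $f^Tf=ff^T=nI-J$, which gives the remaining assertions.
\end{proof}

\section{Small classes}\label{s:small}

Throughout this section we write $t=\sqrt{\log n}$.

\begin{thm}\label{t:key}
There is an absolute constant $n_0$ such that, in every admissible $m$-scheme on $n\geqs n_0$ points with $m\geqs 5000t$, one of the following holds:
\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[{\rm (i)}] For some point $x$, there is an $x$-class $X$ with $2\leqs|X|\leqs 2^{-t}n$.
\item[{\rm (ii)}] For some tuple $S$ of length at most $2500t$, there is an $S$-class $X$ with $2\leqs|X|\leqs n^{19/20}$.
\end{itemize}
\end{thm}

In Sections \ref{ss:cl}--\ref{ss:end} we assume that both (i) and (ii) fail, and we derive a contradiction for large $n$. Every tuple that occurs will have length at most $2100t$, so the results of Section \ref{ss:types} and the failure of (ii) can be applied freely. We call a class \emph{large} if it is not a singleton. Thus a large class has more than $n^{19/20}$ points, and each tuple has at most $n^{1/20}$ large classes. We often use the fact that $2^{O(t)}=n^{o(1)}$.

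\subsection{The closure operator}\label{ss:cl}

\begin{lem}\label{l:cl}
Let $S$ be a tuple and let $x$ be a point.
\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[{\rm (i)}] If $y\in\cl(Sx)\setminus\cl(S)$, then $x\in\cl(Sy)$.
\item[{\rm (ii)}] Each large $S$-class contains at most one point of $\cl(Sx)$.
\item[{\rm (iii)}] We have $|\cl(S)|\leqs n^{1/10}$.
\end{itemize}
\end{lem}

\begin{proof}
In (i), let $X$ and $Y$ be the $S$-classes of $x$ and $y$, and let $d$ be the size of the $Sy$-class of $x$. Counting the pairs with the same type over $S$ as $(x,y)$ gives $|X|=d|Y|$. As $Y$ is large, $d\leqs n^{1/20}$. So the $Sy$-class of $x$ is not large, and $d=1$.

Suppose that $y\neq y'$ are points of $\cl(Sx)$ in the same large $S$-class. By (i) and Lemma \ref{l:basic}(i), we have $y'\in\cl(Syx)=\cl(Sy)$. This contradicts Lemma \ref{l:basic}(ii), and proves (ii).

Finally, the empty tuple has empty closure, and by (ii) each new entry adds at most $n^{1/20}$ points to the closure. This gives (iii).
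\end{proof}

By (iii), any union of $S$-classes with more than $n^{1/10}$ points contains a large $S$-class. In particular, the number of large classes inside a given class cannot decrease when the tuple is extended.

\subsection{A uniform pair of classes}\label{ss:pair}

Let $f$ be the matrix in Lemma \ref{l:flat}. By Lemma \ref{l:half} and the failure of Theorem \ref{t:key}(i), each color in $\Omega^{(2)}$ has valency at least $2^{-t}n$. Now $f$ is constant on colors, its diagonal is zero, and its rows have squared norm $n-1$. It follows that
\begin{equation}\label{e:fup}
f(x,y)^2\leqs 2^t\quad\mbox{for all $x,y\in\Omega$,}
\end{equation}
and that there is a color $R\subseteq\Omega^{(2)}$ on which $f$ takes a constant value $\gamma$ with
\begin{equation}\label{e:gamma}
\gamma^2\geqs 1.
\end{equation}
Fix such a color $R$. We first pass to a pair of classes on which $R$ has few unusually large codegrees.

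\begin{lem}\label{l:pair}
There are a tuple $S_0$ of length at most $2t$ and large $S_0$-classes $X$ and $Y$, not necessarily distinct, with the following properties:
\begin{itemize}\addtolength{\itemsep}{0.5\baselineskip}
\item[{\rm (i)}] The density $\a$ of $R$ on $X\times Y$ is at least $2^{-t}$.
\item[{\rm (ii)}] If $y,y'\in Y$ and $y'\notin\cl(S_0y)$, then at most $2\a^2|X|$ points $x\in X$ satisfy $(x,y),(x,y')\in R$.
\item[{\rm (iii)}] If $x,x'\in X$ and $x'\notin\cl(S_0x)$, then at most $2\a^2|Y|$ points $y\in Y$ satisfy $(x,y),(x',y)\in R$.
\end{itemize}
\end{lem}

\begin{proof}
Begin with the empty tuple and $X=Y=\Omega$, so that (i) holds. Suppose that (ii) fails for $y$ and $y'$. Set $X'=\{x\in X\mid(x,y)\in R\}$, which is a union of $S_0y$-classes and has size $\a|X|$. Let $Y'$ be the $S_0y$-class of $y'$, which is large. Every point of $Y'$ has the same codegree with $y$ as $y'$ does, so the density of $R$ on $X'\times Y'$ exceeds $2\a$.

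At most $n^{1/10}\leqs\a|X'|/2$ points of $X'$ lie in $\cl(S_0y)$. Hence $X'$ contains a large $S_0y$-class $X''$ such that the density of $R$ on $X''\times Y'$ is at least $3\a/2$. Replace $(S_0,X,Y)$ by $(S_0y,X'',Y')$. If (iii) fails, proceed in the same way with the two sides interchanged. A density cannot exceed $1$, so the process stops after at most $2t$ steps.
\end{proof}

Fix $S_0$, $X$, $Y$ and $\a$ as in the lemma, and set $W=X\cup Y$. The situation is unchanged if we interchange $X$ and $Y$ and transpose both $R$ and $f$.

\emph{Until the end of Section \ref{ss:end}, we place $S_0$ in front of every tuple without further mention.} Thus ``$S$-class'', ``type over $S$'' and $\cl(S)$ refer to $S_0S$, while the length of $S$ does not include $S_0$.

For $0\leqs j\leqs 1002t$, let $N_j$ be the greatest number of large $S$-classes contained in $W$, as $S$ ranges over $\Omega^j$. Set
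$$\ell_j=\log N_j,\qquad \bar\ell_j=\frac1j\sum_{i=0}^{j-1}\ell_i\quad(j\geqs 1).$$
Both sequences are nondecreasing, and
\begin{equation}\label{e:top}
0\leqs\ell_j\leqs t^2.
\end{equation}

\begin{lem}\label{l:linear}
We have $\ell_{j+1}\geqs\ell_j+1/20$.
\end{lem}

\begin{proof}
Choose $S\in\Omega^j$ with $N_j$ large classes in $W$. By symmetry, we may assume that at least half of them lie in $Y$. Let $C$ be one of these, choose $x\in X$ uniformly at random, and set $C_x=\{y\in C\mid(x,y)\in R\}$. Both $C_x$ and $C\setminus C_x$ are unions of $Sx$-classes.

The expectation of $|C_x|$ is $\a|C|$. By Lemmas \ref{l:pair}(ii) and \ref{l:cl}(iii),
$$\mathbb{E}\,|C_x|^2\leqs 2\a^2|C|^2+n^{1/10}\a|C|\leqs 3\a^2|C|^2.$$
By the Paley--Zygmund inequality, $|C_x|\geqs\a|C|/2$ with probability at least $1/12$. In this event, $C_x$ contains a large $Sx$-class.

Next suppose that $C\setminus C_x$ contains no large $Sx$-class, so it has at most $n^{1/10}$ points. Then \eqref{e:fup} and \eqref{e:gamma} give
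$$\Big|\sum_{y\in C}f(x,y)\Big|\geqs|C|/2.$$
By Lemma \ref{l:flat}, the squares of these sums, taken over all $x\in\Omega$, total at most $n|C|$. So there are at most $4n/|C|=o(|X|)$ such points $x$.

It follows that $C$ contains at least two large $Sx$-classes with probability at least $1/13$. Every large $S$-class contains at least one large $Sx$-class. Hence $N_{j+1}\geqs(1+1/26)N_j$, and $\log(27/26)>1/20$.
\end{proof}

\subsection{The size of a closed set}\label{ss:closed}

The next lemma bounds a closure in terms of the \emph{average} of the earlier values $\ell_i$. This is where we need the absence of matchings in which several coordinates are deleted.

\begin{lem}\label{l:closed}
If $S\in\Omega^j$ with $1\leqs j\leqs 1002t$, then $|\cl(S)\cap W|\leqs 2^{\bar\ell_j+t}$.
\end{lem}

\begin{proof}
Set $F=\cl(S)\cap W$, which we may assume is nonempty. Call a tuple \emph{independent} if no entry lies in the closure of the entries before it. By Lemmas \ref{l:basic}(i) and \ref{l:cl}(i), closure is transitive and has the exchange property. The Steinitz exchange argument therefore shows that the independent tuples in $F$ define a matroid of rank at most $j$; this argument involves at most $2j+1$ points at a time. The matroid has no loops, since $X$ and $Y$ are large.

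Among the flats of this matroid, choose $F'$ to maximize $|F'|(1+1/j)^{-r}$, where $r$ is the rank of $F'$. Then $1\leqs r\leqs j$, and comparison with $F$ gives $|F'|\geqs|F|/e$. By maximality, each flat properly contained in $F'$ omits at least $|F'|/(j+1)$ of its points. So $F'$ has at least $(|F'|/(j+1))^r$ ordered bases.

Assign the points of $F'$ independently and uniformly to $r$ parts, and call an ordered basis \emph{transversal} if its $i$-th entry lies in the $i$-th part for every $i$. Taking expectations, we may fix an assignment with at least
$$\left(\frac{|F|}{ej(j+1)}\right)^r$$
transversal bases.

We claim that distinct transversal bases have distinct types. Suppose not, and take two of the same type. Let $S'$ consist of the entries in which they agree, and let $\bar u$ and $\bar v$ consist of their remaining entries. By transversality, the entries of $S'\bar u\bar v$ are distinct. The tuples $\bar u$ and $\bar v$ have the same type over $S'$, and the entries of $\bar v$ lie in $F'\subseteq\cl(S'\bar u)$. This contradicts Lemma \ref{l:basic}(ii), and proves the claim.

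Each entry of an independent tuple lies in a large class over the entries before it. By (T2), the independent $r$-tuples in $W$ thus have at most $N_0N_1\cdots N_{r-1}$ types. Taking logarithms, we obtain
$$\log|F|\leqs\bar\ell_r+\log(ej(j+1))\leqs\bar\ell_j+t,$$
since $t$ is large.
\end{proof}

\subsection{Triple products}\label{ss:triple}

Let $S$ be a tuple and let $Z\subseteq X$ be a large $S$-class. We say that a point $y\in Y$ is \emph{attached} to $Z$ if $y\notin\cl(S)$ and $(x,y)\in R$ for at least $\a|Z|/4$ points $x\in Z$. The points attached to $Z$ form a union of large $S$-classes, and we say that these classes are attached to $Z$.

\begin{lem}\label{l:triple}
Let $Z_1,Z_2,Z_3\subseteq X$ be large $S$-classes, not necessarily distinct, and suppose that $d$ classes are attached to all three of them. Suppose also that $|\cl(Sy)\cap W|\leqs\s$ for all $y\in Y$. Then the triples in $Z_1\times Z_2\times Z_3$ have at least $d/\s$ types over $S$.
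\end{lem}

\begin{proof}
Call two large $S$-classes $C,C'\subseteq Y$ \emph{linked} if $\cl(Sy)$ meets $C'$ for some $y\in C$. By (T2) this then holds for every $y\in C$, so each class is linked to at most $\s$ classes, itself included. The relation is symmetric by Lemma \ref{l:cl}(i). We can therefore choose a family $\mathcal{D}$ of at least $d/\s$ pairwise unlinked classes, each of which is attached to $Z_1$, $Z_2$ and $Z_3$.

For $C\in\mathcal{D}$, define a function on $Z_1\times Z_2\times Z_3$ by
$$\Phi_C(x_1,x_2,x_3)=\sum_{y\in C}f(x_1,y)f(x_2,y)f(x_3,y).$$
These functions are $S$-invariant, so it is enough to show that they are linearly independent. With respect to the uniform probability measure on $Z_1\times Z_2\times Z_3$, their inner products are
\begin{equation}\label{e:gram}
\langle\Phi_C,\Phi_{C'}\rangle=\sum_{y\in C}\sum_{y'\in C'}G_1(y,y')G_2(y,y')G_3(y,y'),
\end{equation}
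where
$$G_i(y,y')=\frac1{|Z_i|}\sum_{x\in Z_i}f(x,y)f(x,y').$$

First we estimate the terms with $y'\notin\cl(Sy)$. The vector $|Z_i|\,G_i(y,\cdot)$ is obtained by applying $f^T$ to a vector of squared norm at most $n$, namely the $y$-th column of $f$ restricted to $Z_i$. So Lemma \ref{l:flat} gives
$$\sum_{y''\in\Omega}G_i(y,y'')^2\leqs\frac{n^2}{|Z_i|^2}\leqs n^{1/10}.$$
The function $G_i(y,\cdot)$ is constant on the $Sy$-class of $y'$, which is large. Therefore
$$G_i(y,y')^2\leqs n^{1/10-19/20}=n^{-17/20}.$$
The absolute values of all such terms in \eqref{e:gram}, summed over all $C,C'\in\mathcal{D}$, thus total at most
$$n^2\cdot n^{-51/40}=n^{29/40}.$$

Now consider a term with $y'\in\cl(Sy)$. Here $C=C'$, since distinct members of $\mathcal{D}$ are unlinked, and then $y'=y$ by Lemma \ref{l:cl}(ii). As $y$ is attached to $Z_i$, we have $G_i(y,y)\geqs\a/4$ by \eqref{e:gamma}. So these terms contribute at least
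$$|C|(\a/4)^3\geqs n^{9/10}$$
to each diagonal entry of the Gram matrix, and nothing to the other entries. Since $n^{9/10}>n^{29/40}$, the Gram matrix is positive definite.
\end{proof}

We now apply this lemma repeatedly, keeping one family of classes in $Y$ fixed, in order to subdivide a single class in $X$.

\begin{prop}\label{p:growth}
If $j,r\geqs 1$ and $j+2r\leqs 1002t$, then
$$\ell_{j+2r}\geqs\frac r2\left(\ell_j-\bar\ell_{j+2r}-6t\right).$$
\end{prop}

\begin{proof}
Choose $S\in\Omega^j$ with $N_j$ large classes in $W$. As before, we may assume that at least half of them lie in $Y$. Let $C$ be one of these, and note that the density of $R$ on $X\times C$ is $\a$. At most $\a|X|/4$ points of $X$ lie in $\cl(S)$. Hence the large $S$-classes $Z\subseteq X$ for which $R$ has density at least $\a/2$ on $Z\times C$ cover at least $\a|X|/4$ points.

By averaging, there are a large $S$-class $Z_0\subseteq X$ and a family $\mathcal{C}$ of large $S$-classes in $Y$, with
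\begin{equation}\label{e:family}
|\mathcal{C}|\geqs\a N_j/8,
\end{equation}
such that $R$ has density at least $\a/2$ on $Z_0\times C$ for each $C\in\mathcal{C}$. By biregularity, the same lower bound holds on $Z\times C$ for \emph{every} nonempty subset $Z$ of $Z_0$.

Set $\s=2^{\bar\ell_{j+2r}+t}$ and
$$\Lambda=\frac{\a^4N_j}{1000\,\s}.$$

\vs

\noindent\textbf{Claim.} \emph{Let $S'$ be an extension of $S$ of length at most $j+2r-2$, and suppose that $Z_0$ contains exactly $M$ large $S'$-classes. Then there are points $x_1,x_2$ such that $Z_0$ contains at least $M\sqrt{\Lambda/6}$ large $S'x_1x_2$-classes.}

\begin{proof}[Proof of claim]
Let $\mathcal{Z}$ be the set of large $S'$-classes in $Z_0$, and let $U$ be their union. We estimate the number $K$ of types over $S'$ in $U^3$ in two ways. Attachment is understood with respect to $S'$.

Fix $C\in\mathcal{C}$ and $Z\in\mathcal{Z}$. As $R$ has density at least $\a/2$ on $Z\times C$, at least $\a|C|/4$ points of $C$ are related to at least $\a|Z|/4$ points of $Z$. After discarding $\cl(S')$, we see that at least $\a|C|/5$ points of $C$ are attached to $Z$. By averaging, some point of $C$ is attached to at least $\a M/5$ members of $\mathcal{Z}$. So for at least $(\a M/5)^3$ triples in $\mathcal{Z}^3$, the set $C$ contains an $S'$-class attached to all three members of the triple.

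The sets in $\mathcal{C}$ are disjoint, so different choices of $C$ give different $S'$-classes. By Lemma \ref{l:closed}, the hypothesis on $\s$ in Lemma \ref{l:triple} holds for $S'$. Summing the conclusion of Lemma \ref{l:triple} over $\mathcal{Z}^3$ and using \eqref{e:family}, we obtain
$$K\geqs\frac{(\a M/5)^3|\mathcal{C}|}{\s}\geqs M^3\Lambda.$$

For the upper bound, let $M'\geqs M$ be the greatest number of large $S'x_1x_2$-classes in $Z_0$, over all $x_1,x_2$. The points of $U$ have $M$ types over $S'$. For any $x_1$, the set $U$ contains at most $M'$ large $S'x_1$-classes and, by Lemma \ref{l:cl}(ii), at most $M$ singleton ones. For any $x_1,x_2$, it contains at most $M'$ large $S'x_1x_2$-classes and, by the same lemma, at most $M+M'$ singleton ones. Thus
$$K\leqs M\cdot 2M'\cdot 3M'.$$
Comparing the two estimates gives $M'\geqs M\sqrt{\Lambda/6}$.
\end{proof}

Applying the claim $r$ times, starting from $S'=S$ and $M=1$, we get $N_{j+2r}\geqs(\Lambda/6)^{r/2}$. Finally, $\a\geqs 2^{-t}$ and $t$ is large, so
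$$\log(\Lambda/6)\geqs\ell_j-\bar\ell_{j+2r}-5t-\log 6000\geqs\ell_j-\bar\ell_{j+2r}-6t.$$
The proposition follows.
\end{proof}

\subsection{The contradiction}\label{ss:end}

We complete the proof of Theorem \ref{t:key} by studying the gap
$$g_j=\ell_j-\bar\ell_j.$$
We have $g_j\leqs t^2$ by \eqref{e:top}, and Lemma \ref{l:linear} gives
\begin{equation}\label{e:gap}
g_j=\frac1j\sum_{i=0}^{j-1}(\ell_j-\ell_i)\geqs\frac j{40}.
\end{equation}

\begin{lem}\label{l:double}
Suppose that $j\geqs 1000t$, set $r=\lceil 8t^2/g_j\rceil$, and assume that $j+2r\leqs 1002t$. Then $g_{j+2r}\geqs 2g_j$.
\end{lem}

\begin{proof}
By \eqref{e:gap}, we have $g_j\geqs 25t$. So Proposition \ref{p:growth} and \eqref{e:top} imply that
$$\ell_j-\bar\ell_{j+2r}\leqs 6t+\frac{2t^2}r\leqs\frac{g_j}2.$$
Equivalently, $\bar\ell_{j+2r}-\bar\ell_j\geqs g_j/2$. On the other hand, the sequence $(\ell_i)$ is nondecreasing, so
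$$(j+2r)\bar\ell_{j+2r}\leqs j\bar\ell_j+2r\ell_{j+2r}.$$
This rearranges to $j(\bar\ell_{j+2r}-\bar\ell_j)\leqs 2rg_{j+2r}$. Hence $g_{j+2r}\geqs jg_j/(4r)$, and $r\leqs t\leqs j/8$.
\end{proof}

Set $j_0=\lceil 1000t\rceil$, and define $r_i=\lceil 8t^2/g_{j_i}\rceil$ and $j_{i+1}=j_i+2r_i$. We show by induction that
$$j_i\leqs 1002t\quad\mbox{and}\quad g_{j_i}\geqs 2^i\cdot 25t$$
for all $i$. This holds for $i=0$ by \eqref{e:gap}. If it holds for all $u\leqs i$, then $r_u\leqs 9t^2/g_{j_u}\leqs 2^{-u}\cdot 9t/25$ for these values of $u$. Therefore
$$j_{i+1}\leqs j_0+\frac{36t}{25}\leqs 1002t,$$
and Lemma \ref{l:double} gives $g_{j_{i+1}}\geqs 2g_{j_i}$.

Thus the numbers $g_{j_i}$ are unbounded, although each is at most $t^2$. This contradiction proves Theorem \ref{t:key}.

\subsection{Proof of Theorem \ref{tt:main}}\label{ss:main}

Set $c=\max\{10^5,\sqrt{\log n_0}\}$, with $n_0$ as in Theorem \ref{t:key}. We prove by induction on $n$ that every admissible $m$-scheme on $n$ points satisfies $m\leqs ct$.

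If $n<n_0$, then $m\leqs\log n\leqs ct$ by Lemma \ref{l:half}. So we may assume that $n\geqs n_0$ and $m\geqs 5000t$. In both cases of Theorem \ref{t:key}, we obtain a tuple $S$ of length $j$, with $1\leqs j\leqs 2500t$, and an $S$-class of size $n'\geqs 2$ such that
$$\log n-\log n'\geqs\frac{jt}{50000}.$$
Consequently
$$\sqrt{\log n}-\sqrt{\log n'}\geqs\frac{\log n-\log n'}{2t}\geqs\frac j{10^5}.$$
By Lemma \ref{l:restrict}, there is an admissible $(m-j)$-scheme on $n'$ points. The inductive hypothesis now yields
$$m\leqs j+c\sqrt{\log n'}\leqs j+ct-\frac{cj}{10^5}\leqs ct,$$
which proves Theorem \ref{tt:main}.

\section{Polynomial factoring}\label{s:fac}

It remains to deduce Theorem \ref{tt:fac}. The link between schemes and factoring is due to Ivanyos, Karpinski and Saxena \cite{IKS}, building on work of R\'onyai \cite{Ronyai} and Evdokimov \cite{Evd}. We need the version given in \cite{AIKS}, where matchings are defined as in Section \ref{ss:def}.

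\begin{thm}[\cite{IKS,AIKS}]\label{t:iks}
Assume GRH. Let $F\in\mathbb{F}_q[x]$ have degree $d$ and $d$ distinct roots in $\mathbb{F}_q$, and let $2\leqs m\leqs d$. There is a deterministic algorithm, running in time polynomial in $d^m$ and $\log q$, that either finds a proper factor of $F$, or constructs a homogeneous antisymmetric $m$-scheme with no matching on the set of roots of $F$.
\end{thm}

\begin{proof}[Proof of Theorem \ref{tt:fac}]
Berlekamp \cite{Ber} reduces the problem, in deterministic polynomial time, to finding the roots of polynomials of degree at most $n$ that split into distinct linear factors over the prime field. Let $F$ be such a polynomial, of degree $d\geqs 2$, and set
$$m=1+\left\lfloor\min\{\log d,\,c\sqrt{\log d}\}\right\rfloor,$$
where $c$ is the constant in Section \ref{ss:main}. Then $2\leqs m\leqs d$. By Theorem \ref{tt:main} and Lemma \ref{l:half}, there is no admissible $m$-scheme on $d$ points. So the algorithm in Theorem \ref{t:iks} finds a proper factor of $F$, in time $d^{O(\sqrt{\log d})}(\log q)^{O(1)}$. Fewer than $d$ such steps split $F$ completely.
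\end{proof}

\end{document}
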